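\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newenvironment{proof}{\noindent{\bf Proof}.}{\hspace*{\fill}\rule{1ex}{1.4ex}\par\smallskip}
\newcommand{\p}{\mathbb{P}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\dd}{{\bf d}}
\newcommand{\bd}{\bar d}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\prof}{\mathrm{prof}}
\newcommand{\dist}{\mathrm{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Optimal percolation and local--global convergence of sparse random graphs with given degree sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study bond and site percolation on a sparse random graph with a given degree sequence when the deletions are chosen by an adversary. We prove that the least number of deletions that leaves no component with more than $\alpha n$ vertices, divided by $n$, converges to a constant. The same is true of the minimum bisection. These are instances of a general theorem: such graphs converge in the local--global sense, and the free energy of every finite-range spin system with soft constraints has a limit on them. No convexity is assumed. This answers questions of Hatami, Lov\'asz and Szegedy on random regular graphs and of Bollob\'as and Riordan on $\cG_{n,c/n}$.
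\end{abstract}

\section{Introduction}

A large network can lose its giant component by accident or by design. Accidents are modelled by percolation, in which each edge or each vertex survives independently with probability $p$. On a random graph with a given degree sequence this process is well understood. Using the criterion of Molloy and Reed~\cite{MR}, Fountoulakis~\cite{F} showed, under conditions on the large degrees, that bond and site percolation both have critical probability $L'(1)/L''(1)$. Here $L$ is the generating function of the limiting degree distribution. Later work weakened the hypotheses and determined the order of the giant component~\cite{J,BR2,FJP}.

The physics papers that motivated these results~\cite{AJB,CNSW} also ask what happens under a deliberate attack. If the attacker looks only at the degrees, we again have a percolation process~\cite{J}. If the attacker sees the whole graph and plays optimally, the problem is known as \emph{optimal percolation} or \emph{dismantling}~\cite{MM,BDSZ,JT}. For a graph $G$ on $n$ vertices and $\alpha\in(0,1)$, let $\tau^{bond}_\alpha(G)$ and $\tau^{site}_\alpha(G)$ be the least number of edges and of vertices, respectively, whose deletion leaves no component with more than $\alpha n$ vertices. On a random graph these quantities are concentrated about their means. The difficulty is that the means, divided by $n$, might oscillate as $n$ grows.

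The best known instance of this difficulty is the minimum bisection. Dembo, Montanari and Sen~\cite{DMS} found its asymptotics as the degree tends to infinity. To our knowledge, the existence of a limit at fixed degree has remained open even for random cubic graphs.

The standard tool for such questions is the interpolation method. Bayati, Gamarnik and Tetali~\cite{BGT} used it to prove that the independence ratio and the maximum cut have limits. It was extended to other spin systems by Gamarnik~\cite{G}, to given degree sequences by Salez~\cite{S}, and to the maximum bisection by Huang~\cite{Hu}. The method needs a convexity property of the parameter, and the minimum bisection lacks this property.

It has been expected that limits exist regardless of convexity. Bollob\'as and Riordan~\cite{BR1} introduced metrics that compare the statistics of \emph{all} vertex partitions of two sparse graphs, and conjectured that $\cG_{n,c/n}$ converges in their partition metric. Hatami, Lov\'asz and Szegedy~\cite{HLS} developed this idea under the name of \emph{local--global convergence} and asked whether random regular graphs converge in this sense. The corresponding conjecture for partition functions is the subject of~\cite{G}. In the present paper we prove local--global convergence, and the convergence of the free energy for all positive weights.

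Let $\dd(n)=(d_1,\ldots,d_n)$ be the degree sequence of some simple graph on $V_n=\{1,\ldots,n\}$, where $n$ ranges over an infinite set of integers. Let $M=M(n)$ be the number of edges and $D_i(n)$ the number of vertices of degree $i$. We call $(\dd(n))$ \emph{sparse} if there is a probability distribution $\la=(\la_i)_{i\ge0}$ such that
\begin{equation}\label{sparse}
\frac{D_i(n)}{n}\to\la_i\ \mbox{ for every } i,\qquad \frac{2M}{n}\to\bd:=\sum_i i\la_i\in(0,\infty).
\end{equation}
We impose no condition on the second moment. Let $G_n$ be a uniformly random simple graph with degree sequence $\dd(n)$.

Fix a finite set $S$ of \emph{spins} and a radius $\rho\ge1$. For a multigraph $G$ on $V_n$ and $\sigma:V_n\to S$, the \emph{profile} $\prof(G,\sigma)$ is the law of the isomorphism class of the ball of radius $\rho$, with its spins, around a uniformly random vertex. Profiles are probability measures on a countable set, and we give the space of such measures the total variation metric. For a real function $\Phi$ on this space we put
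\[
Q(G)=\{\prof(G,\sigma):\sigma\in S^{V_n}\},\qquad
Z(G)=\sum_{\sigma\in S^{V_n}}\exp\big(n\,\Phi(\prof(G,\sigma))\big).
\]

\begin{theorem}\label{main}
Let $(\dd(n))$ be sparse, and fix $S$ and $\rho$.
\begin{enumerate}
\item[(i)] The set $Q(G_n)$ converges in probability, in the Hausdorff metric, to a compact set that depends only on $\la$, $S$ and $\rho$.
\item[(ii)] For every continuous $\Phi$, the quantity $\frac1n\log Z(G_n)$ converges in probability to a constant that depends only on $\la$ and $\Phi$.
\end{enumerate}
In both parts, a deviation greater than a fixed $\eps>0$ has probability $e^{-\Omega(n)}$.
\end{theorem}

Part (i), for all $S$ and $\rho$, is the definition of local--global convergence.

\begin{corollary}\label{attack}
If $(\dd(n))$ is sparse, then each of the following, divided by $n$, converges in probability to a constant:
\begin{enumerate}
\item[(a)] $\tau^{bond}_\alpha(G_n)$ and $\tau^{site}_\alpha(G_n)$, for every $\alpha\in(0,1)$;
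\item[(b)] the number of edges in a minimum bisection of $G_n$;
\item[(c)] $\log\sum_\sigma\prod_{uv\in E(G_n)}\psi(\sigma_u,\sigma_v)$, for every symmetric $\psi:S^2\to(0,\infty)$.
\end{enumerate}
\end{corollary}

For bounded degrees we obtain a variational formula for the limit in (ii), in which $n$ does not appear (Theorem~\ref{formula}). We do not obtain numerical values or a rate of convergence.

The idea is to copy a good assignment of spins from one size to another by \emph{planting}. We first choose the spins together with a description of their neighbourhoods, and then choose a random graph that fits them. Usually the planted graph is very different from $G_n$. We show that, if the description is deep enough, any substantial difference would be witnessed by a first moment calculation on the infinite tree. Such a calculation does not depend on $n$, so it would have ruled out the original assignment as well. The steps are set out in Section~\ref{Sketch}.

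\subsection{Theorem~\ref{main} and the classical models}

Random $d$-regular graphs satisfy (\ref{sparse}). The error probabilities are summable, so these graphs converge local--globally with probability 1.

The graph $\cG_{n,c/n}$ is uniform given its degree sequence. Its degrees satisfy (\ref{sparse}) with a Poisson limit, apart from events whose probabilities are summable. Hence the convergence statements above hold for it too, again with probability 1.

Power-law degree sequences with $\la_k=ck^{-\gamma}$ are covered for every $\gamma>2$, provided that the mean degree converges as in (\ref{sparse}). This includes the range $2<\gamma\le3$, in which random failures at a fixed rate never destroy the giant component.

\section{Definitions and sketch of the proof}\label{Sketch}

Until Section~\ref{General} we assume that all degrees are at most a constant $\Delta$ and that $\Phi$ is Lipschitz. We write $H$ for Shannon entropy and $I$ for mutual information, with natural logarithms.

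\medskip\noindent{\bf Configurations.}
A vertex $v$ owns the \emph{points} $(v,1),\ldots,(v,d_v)$, and we write $h\in v$ for these. A \emph{configuration} is a perfect matching of the $2M$ points, which we also regard as a multigraph. Let $\Omega_n$ be the set of configurations, and let $h^*$ be the partner of the point $h$. A \emph{switching} exchanges the partners of two points that lie on different edges.

Let $G$ be uniform in $\Omega_n$, and suppose that a switching changes a function $f$ by at most $K$. Exposing the edges one at a time gives the Azuma--Hoeffding bound (see~\cite{W})
\begin{equation}\label{azuma}
\ex\, e^{t(f(G)-\ex f(G))}\le e^{t^2K^2M/2}\qquad(t\in\mathbb{R}).
\end{equation}
By the Gibbs variational principle, any other random configuration $G'$ then satisfies
\begin{equation}\label{transport}
\ex f(G')\le \ex f(G)+K\sqrt{2M\,(\log|\Omega_n|-H(G'))}.
\end{equation}

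For fixed $k$ and $j\le M/2k$, the expected number of sets of $j$ disjoint cycles of length at most $k$ in $G$ is at most $C^j/j!$, with $C=C(k)$. So the probability of having $\eps n$ cycles of length at most $k$ is $e^{-\omega(n)}$. It follows that in any family of at least $e^{-O(n)}|\Omega_n|$ configurations with vertex labels from a fixed finite set, we may discard a negligible part and assume that there are \emph{few short cycles}. This means $o(n)$ cycles of each fixed length, uniformly over the family.

\medskip\noindent{\bf Trees.}
Our trees have a root $o$, degrees at most $\Delta$, numbered points at every vertex, and vertex labels from a finite set. With the local topology they form a compact space. So do their laws, and we fix a metric $\dist$ for weak convergence. For a labelled configuration $(G,x)$, let $\nu(G,x)$ be the law of its universal cover, rooted at a uniformly random vertex.

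The \emph{branch} $T(h)$ is the component that contains the point $h$ after the edge $hh^*$ is cut, with $h$ distinguished. Its first $r$ levels form $T_r(h)$. Thus $T_1(h)$ records the label and degree of the vertex of $h$ and the number of $h$. The branch $T_{r+1}(h)$ consists of $T_1(h)$ and the branches $T_r(f^*)$ for the other points $f$ of that vertex.

Given a law on trees, a \emph{random point} $h$ is obtained by weighting the tree by the degree $d_o$ and choosing $h\in o$ uniformly. The law is \emph{symmetric} if $d_o$ has distribution $\la$ and the pair $(T(h),T(h^*))$ is exchangeable. Every limit of laws $\nu(G,x)$ as $n\to\infty$ is symmetric.

For a law $\nu$ on trees with spins, $\Phi(\nu)$ denotes the value of $\Phi$ at the law of the ball of radius $\rho$. Until Section~\ref{General} we define $Z(G)$ using $\Phi(\nu(G,\sigma))$. This differs from the earlier definition only through short cycles. We fix $K>0$ such that a switching changes $\log Z$ by at most $K$.

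\medskip\noindent{\bf Models.}
A \emph{model} $\M$ consists of the following.
\begin{itemize}
\item A finite set $X$ of \emph{types}. Each type $x$ has a spin, a degree $d(x)\le\Delta$, and \emph{colours} $c_1(x),\ldots,c_{d(x)}(x)$.
\item A law $\mu$ on $X$ under which $d(x)$ has distribution $\la$. We allow types of probability zero, and assume that every degree up to $\Delta$ has a type.
\item A symmetric law $p(a,b)$ on pairs of colours whose marginal is $p(a)=\bd^{-1}\sum_x\mu(x)|\{i:c_i(x)=a\}|$.
\end{itemize}
We put $\kappa(a,b)=p(a,b)/(p(a)p(b))$, and $\kappa(a,b)=1$ if $p(a)p(b)=0$. The model is \emph{soft} if $\kappa$ is everywhere positive. Writing $I(p)$ for the mutual information of a pair with law $p$, we set
\[
\Sigma(\M)=H(\mu)-H(\la)-\frac{\bd}{2}\,I(p).
\]
A \emph{typing} of a configuration gives each vertex $v$ a type $x_v$ of degree $d_v$, and hence each point $h=(v,i)$ a colour $c(h)=c_i(x_v)$. Its \emph{counts} are the numbers of vertices of each type and the numbers $N_{ab}$ of points $h$ with $(c(h),c(h^*))=(a,b)$.

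\begin{lemma}\label{count}
Suppose that a sequence of attainable counts converges, after normalisation, to $(\mu,p)$. Then the number of typed configurations with these counts is $|\Omega_n|\exp(n\Sigma(\M)+o(n))$.
\end{lemma}
\begin{proof}
The types can be assigned in $\exp(n(H(\mu)-H(\la))+o(n))$ ways. Let $N_a=\sum_bN_{ab}$ and $\hat p(a,b)=N_{ab}/2M$. By Stirling's formula, the number of matchings for a fixed colouring is
\begin{equation}\label{matchings}
\prod_a\frac{N_a!}{\prod_bN_{ab}!}\ \prod_{a<b}N_{ab}!\ \prod_a(N_{aa}-1)!!
=|\Omega_n|\,e^{-MI(\hat p)+O(\log n)}.
\end{equation}
The lemma follows by multiplying the two.
\end{proof}

Such counts always exist: distribute the types with the right frequencies, match all but $o(n)$ points as $p$ prescribes, and match the rest arbitrarily. We fix such counts. The \emph{planted pair} $(\hat G,x)$ is uniform among the typed configurations that have them, so
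\begin{equation}\label{joint}
H(\hat G,x)=\log|\Omega_n|+n\Sigma(\M)+o(n).
\end{equation}
Exposing the neighbourhoods of two random vertices shows that $\nu(\hat G,x)$ converges in probability to the law $\nu_\M$ of the following \emph{Markov tree}. The root has type $x$ with probability $\mu(x)$. Recursively and independently, an unmatched point of colour $a$ is joined to the $i$th point of a new vertex of type $x$ with probability $\mu(x)\kappa(a,c_i(x))/\bd$.

\medskip\noindent{\bf Factors.}
Attach independent uniform variables to the vertices, points and edges of the Markov tree. A \emph{factor} $W$ assigns to each point $h$ a value $W(h)$ in a finite set, by one measurable function of the decorated tree as seen from $h$. With $h$ a random point in the second term, we put
\[
\Sigma(W)=H\big((W(h),W(h^*))_{h\in o}\mid d_o\big)-\frac{\bd}{2}\,H\big(W(h),W(h^*)\big).
\]
The \emph{defect} of the model is $\delta(\M)=\sup_W(-\Sigma(W))$. A constant factor shows that $\delta(\M)\ge0$.

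\begin{lemma}\label{first}
Along some sequence of $n$, let $\cG_n\subseteq\Omega_n$ be such that each $G\in\cG_n$ has a typing $x$ with $\nu(G,x)\to\nu_\M$, uniformly. Then
\[
\limsup\frac1n\log\frac{|\cG_n|}{|\Omega_n|}\le-\delta(\M).
\]
\end{lemma}
\begin{proof}
We may assume that there are few short cycles. Suppose first that $W$ depends on a bounded neighbourhood. Draw the uniform variables on $G$ and evaluate $W$. By Chebyshev's inequality, for some outcome the empirical law of $(W(h),W(h^*))_{h\in v}$ is within $o(1)$ of its law on the tree.

Regard this tuple as the type of $v$, and $(W(h),W(h^*))$ as the colour of $h$. The colours of $h$ and $h^*$ determine each other, so their mutual information is their entropy. There are polynomially many possible counts, and Lemma~\ref{count} gives $|\cG_n|\le|\Omega_n|\exp(n\Sigma(W)+o(n))$. A general factor is a limit in probability of factors of bounded range with the same set of values, and $\Sigma$ is continuous under such limits.
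\end{proof}

The first moment bound of Lemma~\ref{first} turns out to determine the entropy of the planted graph.

\begin{theorem}\label{planted}
For every soft model, $\frac1n\big(\log|\Omega_n|-H(\hat G)\big)\to\delta(\M)$.
\end{theorem}

The \emph{spin tree} of $\M$ is its Markov tree with each type replaced by its spin. Let $\Phi(\M)$ be the value of $\Phi$ at its law, and put
\[
\val(\M)=\Sigma(\M)-H(x_o\mid\mbox{spin tree})+\Phi(\M).
\]

\begin{theorem}\label{formula}
If $G$ is uniform in $\Omega_n$, then
\[
\lim_{n\to\infty}\frac1n\,\ex\log Z(G)=\inf_{\delta>0}\ \sup\{\val(\M):\M\mbox{ is soft and }\delta(\M)\le\delta\}.
\]
\end{theorem}

We prove the upper bound of Theorem~\ref{formula} in Section~\ref{Upper}. We start from the sizes at which $\frac1n\ex\log Z$ approaches its upper limit. We show that switching a small proportion of the edges makes the dominant assignments look like a Markov tree at \emph{every} depth. By Lemma~\ref{first}, the resulting model has small defect. Theorem~\ref{planted} is proved in Section~\ref{Planted}, by building a factor out of the posterior law of the types. The lower bound then follows from (\ref{transport}). We derive it in Section~\ref{Lower}, where we also remove the bound on the degrees.

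Several ingredients come from earlier work. The quantity $\Sigma$ and its Markov approximations go back to Bowen~\cite{Bo} and to Bordenave and Caputo~\cite{BC}. Inequalities like Lemma~\ref{first} were developed by Backhausz and Szegedy~\cite{BS}; see also~\cite{BBS}. The transfer of results from planted to uniform graphs is the quiet planting of~\cite{AC,KZ}. The entropy of planted graphs was determined under a convexity assumption by Coja-Oghlan, Krzakala, Perkins and Zdeborov\'a~\cite{CKPZ}, and Dominguez and Mourrat~\cite{DM} discuss the obstacles without it. Our Lemmas~\ref{pin} and~\ref{cavity} adapt the pinning and cavity arguments of~\cite{Mo,CKPZ}.

\section{The upper bound}\label{Upper}

Let $\varphi^*=\limsup\frac1n\ex\log Z(G)$, with $G$ uniform. For a law $\nu$ on trees with spins and $z\in\mathbb{R}\cup\{\infty\}$, let
\[
\Lambda(\nu,z)=\lim_{\eps\downarrow0}\limsup_{n\to\infty}\frac1n\log
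\frac{|\{(G,\sigma):\dist(\nu(G,\sigma),\nu)<\eps,\ \log Z(G)\le(z+\eps)n\}|}{|\Omega_n|}.
\]
This function is upper semicontinuous, and it is $-\infty$ unless $\nu$ is symmetric. We write $\Lambda(\nu)=\Lambda(\nu,\infty)$.

Suppose that $\Lambda(\nu,z)>-\infty$. A diagonal argument gives, along a sequence of $n$, families of at least $|\Omega_n|\exp(n\Lambda(\nu,z)-o(n))$ pairs $(G,\sigma)$ with few short cycles, on which $\nu(G,\sigma)\to\nu$ and $\log Z(G)\le(z+o(1))n$ uniformly. We call these \emph{witnessing families}.

There is a law $\nu_0$ with
\begin{equation}\label{start}
\Lambda(\nu_0,\varphi^*)+\Phi(\nu_0)\ge\varphi^*.
\end{equation}
Indeed, otherwise a finite cover of the space of laws gives an $\eps>0$ such that, for large $n$, the sum of $Z(G)$ over all $G$ with $\log Z(G)\le(\varphi^*+\eps)n$ is at most $|\Omega_n|e^{(\varphi^*-\eps)n}$. But by (\ref{azuma}), along a subsequence most $G$ have $\log Z(G)=(\varphi^*+o(1))n$.

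The \emph{depth-$r$ type} of a vertex $v$ is $(\sigma_v,(T_r(h^*))_{h\in v})$. It determines the \emph{depth-$r$ colour} $(T_r(h),T_r(h^*))$ of each $h\in v$. The laws of these types and colours under a symmetric $\nu$ form a model $\M_r(\nu)$, and we put $\Sigma_r(\nu)=\Sigma(\M_r(\nu))$.

An arbitrary typing by depth-$r$ types is \emph{consistent} at an edge if the colour of one end is the reverse of the colour of the other. Suppose that a typing is consistent at all edges within distance $r$ of $v$. Then the type of $v$ is its true depth-$r$ type for the spins that the typing prescribes. This follows by induction on the depth, since $T_{j+1}$ is assembled from the neighbouring branches $T_j$.

The next lemma is a version of results in~\cite{Bo,BC}.

\begin{lemma}\label{limit}
If $\nu$ is symmetric, then $\Lambda(\nu)=\inf_r\Sigma_r(\nu)=\lim_r\Sigma_r(\nu)$.
\end{lemma}
\begin{proof}
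The depth-$r$ typing determines $\sigma$, so $\Lambda(\nu)\le\Sigma_r(\nu)$ by Lemma~\ref{count}. Conversely, every planted pair of $\M_r(\nu)$ is consistent at all but $o(n)$ edges. Hence all but $o(n)$ of its types are true types, and each $(G,\sigma)$ arises from $e^{o(n)}$ planted pairs. For fixed $\eps$, large $r$ and then large $n$, these pairs satisfy $\dist(\nu(G,\sigma),\nu)<\eps$. Thus $\Lambda(\nu)\ge\limsup_r\Sigma_r(\nu)$.
\end{proof}

Fix $R\ge\rho$. In the rest of this section $x_v$ and $c(h)$ denote depth-$R$ types and colours, and
\[
D(\nu)=\Sigma_R(\nu)-\Lambda(\nu)\ge0.
\]
Let $p_r$ be the law of $(T_r(h),T_r(h^*))$ under $\nu$. Let $\theta(\nu)$ be the least $\theta\ge0$ such that
\begin{equation}\label{cross}
p_r(A,B)\,p_r(A',B')\le e^{\theta}\,p_r(A,B')\,p_r(A',B)
\end{equation}
whenever $r\ge R$, the branches $A,A'$ agree on their first $R$ levels, and so do $B,B'$. If there is no such $\theta$, put $\theta(\nu)=\infty$. It is essential that the constants in the next two lemmas do not depend on $R$.

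\begin{lemma}\label{lsi}
Let $\nu$ be symmetric. Then $D(\nu)\le2\bd\,\theta(\nu)^2$. If $\theta(\nu)=0$, then the tree labelled by its depth-$R$ types is the Markov tree of $\M_R(\nu)$.
\end{lemma}
\begin{proof}
Let $\theta=\theta(\nu)<\infty$ and condition on $c(h)$. Let $P$ be the conditional law of $(T_r(h),T_r(h^*))$ and $P'$ the product of its marginals. Summing (\ref{cross}) and its reverse over $A',B'$ gives $e^{-\theta}P'\le P\le e^\theta P'$. The relative entropy of $P$ with respect to $P'$ is therefore at most $\sum(P-P')\log(P/P')\le2\theta^2$. Letting $r\to\infty$, we get
\[
I(T(h);T(h^*)\mid c(h))\le2\theta^2.
\]

For $h\in o$, the pair $(T(h),c(h))$ determines $x_o$ and the branches $T(f^*)$ at all other points $f\in o$. By the chain rule, the entropy of the depth-$r$ type of $o$ is at least
\[
H(x_o)+\bd\,H(T_r(h^*)\mid T(h),c(h)).
\]
By symmetry, the entropy of the depth-$r$ colour is at most $H(c(h))+2H(T_r(h^*)\mid c(h))$. Hence
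\[
\Sigma_r(\nu)\ge\Sigma_R(\nu)-\bd\,I(T_r(h^*);T(h)\mid c(h))\ge\Sigma_R(\nu)-2\bd\,\theta^2,
\]
and Lemma~\ref{limit} gives the first claim.

If $\theta=0$, the two typed branches at an edge are independent given its colour. So, given $x_o$, the typed branches $T(h^*)$ for $h\in o$ are independent, and each has a law that depends only on $c(h)$. By symmetry the same description applies at the first vertex of each branch. Iterating gives the Markov tree.
\end{proof}

\begin{lemma}\label{switch}
Suppose that $\Lambda(\nu)>-\infty$ and $0<\theta<\theta(\nu)$. For every sufficiently small $t>0$ there is a symmetric law $\nu_t$ with $\M_R(\nu_t)=\M_R(\nu)$ such that, for all $z\in\mathbb{R}\cup\{\infty\}$,
\[
\Lambda(\nu_t,z+Kt)\ge\Lambda(\nu,z)+\theta t.
\]
\end{lemma}
\begin{proof}
Choose $r,A,B,A',B'$ that violate (\ref{cross}) for this $\theta$. Put $q=p_r(A,B)p_r(A',B')$ and choose $q'$ with
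\[
p_r(A,B')\,p_r(A',B)<q'<e^{-\theta}q.
\]
Call $(T_r(h),T_r(h^*))$ the \emph{class} of $h$, and let $\ell=\lfloor tn\rfloor$.

Take $(G,\sigma)$ in a witnessing family for $(\nu,z)$. Choose uniformly a list $h_1,g_1,\ldots,h_\ell,g_\ell$ of points on distinct edges, with each $h_j$ of class $(A,B)$ and each $g_j$ of class $(A',B')$. Exchange the partners of $h_j$ and $g_j$ for every $j$, and call the result $G'$. Then $\log Z(G')\le\log Z(G)+K\ell$. Since $c(h_j)=c(g_j)$, the old depth-$R$ typing is consistent on $G'$, so no depth-$R$ type changes.

We claim that $\nu(G',\sigma)$ converges in probability to a law $\nu_t$ that does not depend on $z$ or on the family. Explore $G'$ to a fixed depth from a random vertex, revealing the list as it is needed. The edges we meet are selected asymptotically independently, with probabilities determined by their classes, $t$ and $\nu$. At a selected edge we continue from an asymptotically uniform point of a prescribed class. Thus the exploration uses boundedly many bounded neighbourhoods of $(G,\sigma)$. With probability $1-o(1)$ these are disjoint trees, and their limiting laws are determined by $\nu$. Two such explorations are asymptotically independent, and the claim follows.

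We now count. Below, $C$ is independent of $t$, $z$ and $n$. Each pair $(G,\sigma)$ has at least $(2M)^{2\ell}(q-Ct)^\ell$ lists. Call $j$ \emph{clean} if $h_j$ has class $(A,B')$ and $g_j$ has class $(A',B)$ in $G'$. This holds unless one of the two edges is within distance $2r$ of another selected edge or of a short cycle, which has probability at most $Ct+o(1)$. Hence at least half of the lists are \emph{good}: they have at most $3Ct\ell$ indices that are not clean, and they give $\dist(\nu(G',\sigma),\nu_t)=o(1)$.

Conversely, $G'$ and the list determine $G$. At most $C\ell$ points change class. So, for small $t$, the product of the numbers of points of classes $(A,B')$ and $(A',B)$ in $G'$ is at most $(2M)^2q'$. A given $(G',\sigma)$ therefore arises from at most
\[
(2M)^{2\ell}\sum_{i\le3Ct\ell}\binom{\ell}{i}(q')^{\ell-i}\le(2M)^{2\ell}(q'+\eps_t)^\ell
\]
good lists, where $\eps_t\to0$ as $t\to0$. For small $t$, the number of distinct pairs $(G',\sigma)$ is thus at least $\frac12e^{\theta\ell}$ times the size of the family.
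\end{proof}

We combine the two lemmas in the way that Otto and Villani~\cite{OV} pass from a logarithmic Sobolev inequality to a transport inequality. Fix $\delta>0$ and put $K'=5K\sqrt{\bd}$. By (\ref{start}), $\Lambda(\nu_0)$ is finite, so Lemma~\ref{limit} lets us choose $R$ with $K'\sqrt{D(\nu_0)}\le\delta$. Let $\M=\M_R(\nu_0)$. Consider the pairs $(\nu,z)$ with $\nu$ symmetric,
\[
\M_R(\nu)=\M,\qquad \varphi^*\le z<\infty,\qquad \Lambda(\nu,z)\ge\varphi^*-\Phi(\nu_0).
\]
They form a closed set that contains $(\nu_0,\varphi^*)$. On this set the function $z+K'\sqrt{D(\nu)}$ is lower semicontinuous and has compact sublevel sets. Let $(\nu,z)$ minimise it. Then $z\le\varphi^*+\delta$.

Suppose that $D=D(\nu)>0$. By Lemma~\ref{lsi} we may apply Lemma~\ref{switch} with $\theta=\sqrt{D/(4\bd)}$. Used with our $z$, it shows that $(\nu_t,z+Kt)$ lies in the set. Used with $\infty$, it gives $D(\nu_t)\le D-\theta t$, and so
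\[
\sqrt{D(\nu_t)}\le\sqrt D-\frac{t}{4\sqrt{\bd}}.
\]
The function decreases by at least $Kt/4$, a contradiction. Hence $D(\nu)=0$. Then also $\theta(\nu)=0$, since otherwise Lemma~\ref{switch} would give $D(\nu_t)<0$. By Lemma~\ref{lsi}, the depth-$R$ types under $\nu$ form the Markov tree of $\M$.

Take a witnessing family for $(\nu,z)$, and let $\cG_n$ be the set of configurations that occur in it. As $\Phi(\nu)=\Phi(\nu_0)$, each $G$ occurs with at most $Z(G)\exp(-n\Phi(\nu_0)+o(n))$ assignments $\sigma$. Therefore
\[
|\cG_n|\ge|\Omega_n|\,e^{(\varphi^*-z)n-o(n)}\ge|\Omega_n|\,e^{-\delta n-o(n)},
\]
and each $G\in\cG_n$ has a typing $x$ with $\nu(G,x)\to\nu_\M$.

It remains to make the model soft. For $\eta\in(0,1)$, let $\M^\eta$ be $\M$ with $\kappa$ replaced by $(1-\eta)\kappa+\eta$. Select each edge of $G$ with probability $\eta$, rematch the points of the selected edges uniformly, and keep the typing $x$. Exploring as in Lemma~\ref{switch} shows that the result $G'$ satisfies $\nu(G',x)\to\nu_{\M^\eta}$ in probability. This operation preserves the uniform measure on $\Omega_n$. Hence at least $(1-o(1))|\cG_n|$ configurations have such a typing, and Lemma~\ref{first} gives $\delta(\M^\eta)\le\delta$.

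Under $\M$, the type $x_o$ is a function of a bounded part of the spin tree. So, as $\eta\to0$,
\[
\val(\M^\eta)\to\Sigma_R(\nu_0)+\Phi(\nu_0)\ge\varphi^*.
\]
As $\delta$ was arbitrary, $\varphi^*$ is at most the right-hand side in Theorem~\ref{formula}.

\section{Planted graphs}\label{Planted}

In this section we prove Theorem~\ref{planted}. Fix a soft model and let $(\hat G,x)$ be its planted pair. With probability $1-o(1)$, $\hat G$ lies in a family $\cG_n$ as in Lemma~\ref{first}. Since
\[
H(\hat G)\le\log2+\log|\Omega_n|+\p[\hat G\in\cG_n]\log\frac{|\cG_n|}{|\Omega_n|},
\]
the lower limit in the theorem is at least $\delta(\M)$. By (\ref{joint}), it remains to show that
\begin{equation}\label{goal}
\limsup\frac1nH(x\mid\hat G)\le\Sigma(\M)+\delta(\M).
\end{equation}
We pass to a subsequence along which the left-hand side is a limit. Constants $C$ may now depend on the model.

\subsection{Partial observations}

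Fix $\gamma\in(0,1/4)$, and choose $s,u$ independently and uniformly from $[\gamma,2\gamma]$. We \emph{hide} each edge with probability $s$ and \emph{pin} each vertex with probability $u$, independently. The \emph{observation} $O$ consists of $s$, $u$, the set $E$ of visible edges, and the pinned vertices with their types. The \emph{posterior}, that is, the law of $x$ given $O$, is obtained by conditioning on $E\subseteq\hat G$ and on the pinned types.

A point is \emph{free} if $E$ does not cover it. For a free point $g$, let $m_g(O)$ be the posterior law of $c(g)$. Let $\pi(O)$ be the empirical law of these vectors over all free points.

\begin{lemma}\label{pin}
Let $v_1,\ldots,v_j$ be independent uniform vertices, with $j$ fixed. The expected total variation distance between the posterior law of $(x_{v_1},\ldots,x_{v_j})$ and the product of its marginals tends to $0$.
\end{lemma}
\begin{proof}
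Fix $s$ and $v_1,\ldots,v_i$, and put $\xi=(x_{v_1},\ldots,x_{v_i})$. Differentiating in the pinning probability gives
\[
-\frac{d}{du}H(\xi\mid O)=\frac1{1-u}\sum_vI(\xi;x_v\mid O).
\]
So the average of $I(\xi;x_v\mid O)$ over $u$ and $v$ is at most $i\log|X|/(\gamma n)$. Sum over $i<j$ and apply Pinsker's inequality.
\end{proof}

By compactness we may assume that $(s,u,\pi(O))$ converges in law to a random triple $(s,u,\pi)$. The empirical law of the colours of the free points tends to $p$. Taking posterior expectations shows that $\pi$ almost surely has mean $p$.

Given $(s,u,\pi)$, we define a corresponding experiment on the Markov tree. Hide edges and pin vertices as above. For $r\ge1$, the \emph{inner} vertices are those joined to $o$ by a visible path of length less than $r$. The \emph{boundary points} are the far ends of the visible edges that leave the set of inner vertices. A boundary point $g$ of colour $b$ receives an independent \emph{message} $m_g$ with law $m(b)\pi(dm)/p(b)$.

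The observation $\cO_r$ consists of the inner vertices with their points and visible edges, their pins and pinned types, and the boundary messages. Given $\cO_r$, the law of the inner types and boundary colours is proportional to
\begin{equation}\label{post}
\prod_{v\ \mathrm{inner}}\mu(x_v)\prod_{gg^*\ \mathrm{visible}}\kappa(c(g),c(g^*))\prod_{g\ \mathrm{boundary}}m_g(c(g)),
\end{equation}
restricted to types that have the right degrees and agree with the pins.

Define inner vertices and boundary points in the same way around a uniform vertex $o$ of $\hat G$. Let $O^-$ be obtained from $O$ by hiding all edges at inner vertices and unpinning these vertices. Give each boundary point the message $m_g(O^-)$.

\begin{lemma}\label{cavity}
Fix $r$.
\begin{enumerate}
\item[(a)] This neighbourhood, with its pins and messages and together with $(s,u,\pi(O))$, converges in law to $(\cO_r,s,u,\pi)$.
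\item[(b)] The distance between (\ref{post}) and the posterior law of the inner types and boundary colours tends to $0$ in probability. This remains true if an edge of the neighbourhood is hidden in $O$ and its factor $\kappa$ is omitted from (\ref{post}).
\item[(c)] For two independent roots, the two collections of types and colours are asymptotically independent under the posterior.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a vertex \emph{bare} if it is unpinned and all its points are free. With probability $1-o(1)$ the following counts hold. There are $(s\bd\,p(a,b)+o(1))n$ free points of colour $a$ whose partner has colour $b$, and there are $(\mu(x)s^{d(x)}(1-u)+o(1))n$ bare vertices of type $x$.

Bare vertices of equal degree are exchangeable given $O$. So if $\la_d>0$, the posterior law of the type of a bare vertex of degree $d$ tends in probability to $\mu$ conditioned on degree $d$. Given $(O,x)$, the hidden edges form a uniform matching of the free points with prescribed counts. So, when the above counts hold, any $k$ given disjoint pairs of free points whose colours have positive probability lie in $\hat G$ with probability
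\begin{equation}\label{pairs}
(1+o(1))\,(s\bd n)^{-k}\prod\kappa,
\end{equation}
where the product is over the $k$ pairs.

A \emph{pattern} is a fixed forest of inner vertices and boundary points, with $j$ elements in all. Its inner vertices have numbered points and degrees in the support of $\la$. A \emph{placement} $\iota$ maps the inner vertices to bare vertices of the same degrees and the boundary points to free points, using $j$ distinct vertices. A set $F$ of $k$ edges of the pattern then becomes a set $F_\iota$ of pairs of free points. Consider two measures on triples $(O,\iota,x)$:
\[
\Gamma=n^{k-j}\,\p[O,x]\;\p[F_\iota\subseteq\hat G\mid O,x],\qquad
\Gamma'=n^{-j}\,\p[O,x]\;(s\bd)^{-k}\prod_{F_\iota}\kappa.
\]
Their ratio tends to 1 wherever (\ref{pairs}) applies. The remaining triples have mass $o(1)$ under both measures. For $\Gamma$, this is because a configuration contains $F_\iota$ for $O(n^{j-k})$ placements, and only $o(n^{j-k})$ of these meet a given set of $o(n)$ vertices. Hence $\|\Gamma-\Gamma'\|\to0$.

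Given $(O,\iota)$, the law of $x$ under $\Gamma$ is the posterior after $F_\iota$ is made visible. Under $\Gamma'$ it is the posterior given $O$, reweighted by $\prod\kappa$. Since $\kappa$ is bounded above and away from zero, the $(O,\iota)$-marginal of $\Gamma'$ is within constant factors of $n^{-j}\p[O]$.

Now apply Lemma~\ref{pin} and the remark on bare vertices. Outside a set of pairs $(O,\iota)$ of mass $o(1)$, and for all $F$ simultaneously, the posterior after $F_\iota$ is made visible is within $o(1)$ of (\ref{post}), with edge set $F$ and messages $m_g(O)$. Pinning inner vertices to types in the support of $\mu$ conditions on an event whose probability under (\ref{post}) is bounded below. So it preserves this approximation.

Next let the pattern be a rooted tree with $i$ inner vertices, $l$ of which are designated as pinned. Let $F$ consist of all its $k=j-1$ edges. The probability that the neighbourhood of $o$ has this form, with given values of $(O^-,\iota,x)$, is
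\[
\Big(\frac{1-s}{s}\Big)^k\Big(\frac{u}{1-u}\Big)^l\,\Gamma(O^-,\iota,x).
\]
Replace $\Gamma$ by $\Gamma'$ and sum over placements. Writing $f$ for the number of free points at inner vertices, we obtain asymptotically the weight (\ref{post}) multiplied by
\[
\bd^{\,1-i}\,s^f(1-s)^k\,u^l(1-u)^{i-l}\prod_{g\ \mathrm{boundary}}\pi(O^-)(dm_g).
\]
This is the corresponding probability on the Markov tree. These probabilities sum to 1, and they are weakly continuous in $(s,u,\pi)$. This proves (a) with $\pi(O^-)$ in place of $\pi(O)$. It also proves (b), since the exceptional set has mass $o(1)$.

Finally, (\ref{post}) factorises over the components of a pattern. Using two components gives (c). Adding an isolated boundary point to the pattern shows that $m_g(O)-m_g(O^-)\to0$ in probability for a uniform free point $g$. So $\pi(O)$ and $\pi(O^-)$ are asymptotically equal, which completes (a).
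\end{proof}

\subsection{The messages are functions of the tree}

For a message $m$, let $L_m(a)=\sum_b\kappa(a,b)m(b)$. This is continuous in $m$ and bounded away from zero. By (\ref{post}), the posterior colour law at a free point $h=(v,i)$ is computed from the incoming messages by the recursion
\begin{equation}\label{bp}
m_h(a)\ \propto\ \sum_x\mu(x)\prod_{f}L_{m_{f^*}}(c_f(x)).
\end{equation}
The sum is over the types of degree $d_v$ with $c_i(x)=a$ that agree with the pin at $v$, if there is one. The product is over the points $f\in v$ other than $h$ whose edge is visible, and $c_f(x)$ is the colour that $x$ gives to $f$.

A \emph{marked branch} is a branch together with its types, its pins and its hidden edges. In the terminology of Aldous and Bandyopadhyay~\cite{AB}, the next lemma says that the recursion is endogenous once the types are given.

\begin{lemma}\label{endo}
For almost every $(s,u,\pi)$ there is a measurable rule that assigns to each point $g$ of the Markov tree a message $m_g$, depending only on the marked branch $T(g)$, with two properties. The messages satisfy (\ref{bp}). For a random point $h$, the law of $m_h$ given $c(h)=b$ is $m(b)\pi(dm)/p(b)$.
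\end{lemma}
\begin{proof}
Given $O$, the posterior $m_h(O)$ at a uniform free point has law $\pi(O)$. Apply Lemma~\ref{cavity} with $r=1$. It shows that, for almost every $(s,u,\pi)$, the output of (\ref{bp}) at a random point has law $\pi$ when the inputs are the boundary messages of $\cO_1$. The output is a posterior law, so its joint law with $c(h)$ is $m(b)\pi(dm)$.

One step of the recursion therefore turns independent messages at one level into independent messages, with the correct laws, at the level above. By Kolmogorov's extension theorem, we can put messages on $h$ and on all points of $T(h)$ that face the root, in such a way that (\ref{bp}) holds throughout and the following is true.

Let $\cF_r$ be generated by the marked branch $T_r(h)$ and by which of the edges leaving it are hidden. Call these the edges of level $r$. Given $\cF_r$, the messages $m_g$ at their far ends are independent, and $m_g$ has law
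\begin{equation}\label{channel}
L_m(a)\,\pi(dm),\qquad\mbox{where } a=c(g^*).
\end{equation}
Let $m_h^e$ be the message recomputed with the edge $e$ hidden, and let $|\cdot|$ be the Euclidean norm. The Efron--Stein inequality gives
\begin{equation}\label{ES}
\ex\,\big|m_h-\ex[m_h\mid\cF_r]\big|^2\le J_r:=\ex\sum_{e\ \mathrm{of\ level}\ r}|m_h-m_h^e|^2 .
\end{equation}
Here $J_r$ is a function of $(s,u,\pi)$.

We bound $\sum_rJ_r$ on the finite graph. Fix $u$ and a point $h$, keep the edge at $h$ hidden, and write $m(E)$ for the posterior law of $c(h)$. Let $q(s)=\ex|m(E)|^2\in[0,1]$. The number of hidden edges is known from $O$. So revealing a uniformly chosen hidden edge $e$ not containing $h$ changes the posterior to $m(E+e)$, and this is a martingale step. In the sums below $e$ never contains $h$. By Russo's formula,
\begin{align*}
-q'(s)&=\frac1s\,\ex\sum_{e\ \mathrm{hidden}}\big(|m(E+e)|^2-|m(E)|^2\big)\\
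&=\frac1s\,\ex\sum_{e\ \mathrm{hidden}}|m(E+e)-m(E)|^2
=\frac1{1-s}\,\ex\sum_{e\in E}|m(E)-m(E-e)|^2 .
\end{align*}
The expectation of the last sum, averaged over $s$, $u$ and $h$, is thus at most $1/\gamma$. Keep only the edges of the first $r_0$ levels, and let $n\to\infty$ using Lemma~\ref{cavity}. This gives $\ex\sum_{r\le r_0}J_r\le1/\gamma$ for every $r_0$.

Hence $J_r\to0$ almost surely, and by (\ref{ES}) the message $m_h$ is a measurable function of the marked branch. Given its colour, each sub-branch with its messages has the same law as the whole branch with that colour. So the same function gives the messages on the sub-branches. We use it to define $m_g$ at every point of the Markov tree.
\end{proof}

From now on the boundary messages in $\cO_r$ are these functions, so that $\cO_{r+1}$ determines $\cO_r$.

\subsection{Two entropy estimates}

For a point $h$, let $y_h=(c(h),c(h^*))$ if its edge is visible, and $y_h=\emptyset$ otherwise. For a vertex $v$, let $y_v=(x_v,(y_h)_{h\in v})$.

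We need a little extra information. Independently of everything else, \emph{tag} each point with probability $w=\gamma^2/\Delta$. A tag reveals the colour of its point. The messages do not use the tags. For fixed $(s,u,\pi)$ and a random point $h$, define
\[
H_V=\lim_{r\to\infty}H\big(y_o\mid\cO_r,\ \mbox{tags at inner vertices}\big),\qquad
H_E=H(y_h\mid\cO_1).
\]
The limit exists because the sequence is non-increasing. By (\ref{post}), $H_E$ is also the entropy of $y_h$ given the visibility of $h$ and, if $h$ is visible, the messages $m_h$ and $m_{h^*}$.

\begin{lemma}\label{bethe}
We have $\displaystyle\lim\frac1nH(x\mid\hat G)\le\ex\Big[H_V-\frac{\bd}2H_E\Big]+C\gamma$.
\end{lemma}
\begin{proof}
Revealing the pinned types costs at most $2\gamma n\log|X|$, so $H(x\mid\hat G)\le H(x\mid O)+C\gamma n$.

Fix $k$. Given $O$, draw $k$ samples from the posterior, independently of each other and of $(\hat G,x)$. Let ${\bf y}_v$ and ${\bf y}_h$ be the resulting $k$-tuples of values of $y_v$ and $y_h$, and let ${\bf y}=({\bf y}_v)_v$. Then
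\begin{equation}\label{replica}
kH(x\mid O)=H({\bf y}\mid O,\hat G)\le H({\bf y}\mid\hat G)=H({\bf y})+H(\hat G\mid{\bf y})-H(\hat G).
\end{equation}
We bound the three terms. First, $H(\hat G)\ge\log|\Omega_n|-Cn$ by (\ref{joint}).

Second, the empirical distribution of the $k$ entries of ${\bf y}_v$ is a sufficient statistic for $O$, and it takes at most $(k+1)^C$ values. Hence
\[
H({\bf y})\le\sum_vH({\bf y}_v)\le k\sum_vH(y_v\mid O)+Cn\log(k+1).
\]

Third, let $\hat q$ be the empirical law of ${\bf y}_h$ over all points. The tuple ${\bf y}_{h^*}$ is obtained from ${\bf y}_h$ by reversing each pair. So (\ref{matchings}) gives
\[
H(\hat G\mid{\bf y})\le\log|\Omega_n|-M\,\ex H(\hat q)+o(n).
\]
By Lemma~\ref{cavity}(c), the variance of each coordinate of $\hat q$ given $O$ tends to $0$ in probability. By concavity of entropy, it follows that $\ex H(\hat q)\ge kH(y_h\mid O)-o(1)$, where the right-hand side is averaged over $h$.

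Substitute these bounds in (\ref{replica}), divide by $kn$, and let $n\to\infty$ and then $k\to\infty$. Averaging over $o$ and $h$, we obtain
\[
\frac1nH(x\mid O)\le H(y_o\mid O)-\frac{\bd}2H(y_h\mid O)+o(1).
\]
By Lemma~\ref{cavity}, $H(y_h\mid O)\to\ex H_E$.

It remains to compare $H(y_o\mid O)$ with $H_V$. All the tags together reveal no more than we would learn by raising the pinning probability from $u$ to $u+\Delta w$. The entropy $H(y_o\mid O)$ is a bounded non-increasing function of the pinning probability. Averaging over $u$, the tags therefore reduce it by at most $C\Delta w/\gamma=C\gamma$. Keeping only the tags at inner vertices and applying Lemma~\ref{cavity}, we get for every $r$
\[
\limsup H(y_o\mid O)\le\ex\,H(y_o\mid\cO_r,\ \mbox{tags at inner vertices})+C\gamma.
\]
Now let $r\to\infty$.
\end{proof}

To apply the definition of the defect, we must replace the messages by a factor with finitely many values. We shall use the tags to recover the exact messages from rounded ones. This device resembles channel upgrading in coding theory~\cite{TV}. Below, $\eps(\gamma)$ denotes a quantity that depends only on $\gamma$ and the model, and tends to $0$ with $\gamma$.

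\begin{lemma}\label{factor}
For almost every $(s,u,\pi)$,
\[
H_V-\frac{\bd}2H_E\le\Sigma(\M)+\delta(\M)+\eps(\gamma).
\]
\end{lemma}
\begin{proof}
Partition the space of messages into finitely many Borel \emph{cells}, so small that $L_m(a)\ge(1-w)L_{m'}(a)$ for all $a$ whenever $m,m'$ lie in one cell.

We define a factor $W_r$. If the edge at $h$ is hidden, let $W_r(h)=\emptyset$. Otherwise consider the vertices of $T_r(h)$ that are reached from $h$ along visible edges. At each of them, $W_r(h)$ records:
\begin{itemize}
\item the degree, and which of its edges are visible;
\item the pin and the tags, with the type and colours that they reveal;
\item the number of its point $g$ that faces the edge $hh^*$, and the cell of $m_g$.
\end{itemize}
Let $W_\infty(h)=(W_r(h))_{r\ge1}$.

\smallskip
\emph{Claim. If $h$ is visible, then $m_h$ is almost surely a function of $W_\infty(h)$.}
\smallskip

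Let $g$ be the far end of a visible edge of level $r$ that is reached from $h$ along visible edges, and let $a=c(g^*)$. By (\ref{channel}), the law of $m_g$ given $\cF_r$ and its cell $U$ has density proportional to $L_m(a)$ with respect to $\pi(\cdot\mid U)$. By the choice of the cells this density is at least $1-w$. So the law can be written as
\[
(1-w)\,\pi(\cdot\mid U)+w\,\pi_{a,U}
\]
for some probability measure $\pi_{a,U}$. If $g^*$ is not tagged, draw $\tilde m_g$ from $\pi(\cdot\mid U)$. If it is tagged, then $a$ is known, and we draw $\tilde m_g$ from $\pi_{a,U}$. This uses only $W_\infty(h)$ and fresh randomness.

The tags are independent of $\cF_r$ and of the messages. So, given $\cF_r$, the variables $\tilde m_g$ are independent and have exactly the laws (\ref{channel}). Run (\ref{bp}) from these values to obtain $\tilde m_h$. Given $\cF_r$, it has the same law as $m_h$. Hence (\ref{ES}) gives $\ex|\tilde m_h-m_h|^2\le4J_r$. It follows that
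\[
\ex\big|m_h-\ex[m_h\mid W_\infty(h)]\big|^2\le4J_r\to0,
\]
with all expectations conditional on $h$ being visible. This proves the claim.

\smallskip
Write $W=W_r$, $\mathrm{In}=(W(h^*))_{h\in o}$ and $\mathrm{Out}=(W(h))_{h\in o}$. Given $y_o$, the entries of $\mathrm{In}$ are independent, and the law of $W(h^*)$ depends only on $y_h$. Given $y_h$, the values $W(h)$ and $W(h^*)$ are independent. Put $\beta=H(W(h^*)\mid y_h)=H(W(h)\mid y_h)$. Then
\begin{align*}
H(\mathrm{In}\mid d_o)&=\bd\,\beta+H(y_o\mid d_o)-H(y_o\mid\mathrm{In}),\\
H(W(h),W(h^*))&=2\beta+H(y_h)-H(y_h\mid W(h),W(h^*)).
\end{align*}
The terms in $\beta$ cancel in $\Sigma(W)$, and so
\begin{align*}
-\delta(\M)\le\Sigma(W)={}&\Big[H(y_o\mid d_o)-\frac{\bd}2H(y_h)\Big]+H(\mathrm{Out}\mid\mathrm{In})\\
&-H(y_o\mid\mathrm{In})+\frac{\bd}2H(y_h\mid W(h),W(h^*)).
\end{align*}
We estimate the four terms as $r\to\infty$.

The bracket is continuous in $s$ and equals $\Sigma(\M)$ at $s=0$. So it is at most $\Sigma(\M)+\eps(\gamma)$.

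The vector $\mathrm{Out}$ is determined by $\mathrm{In}$, the pin and tag data at $o$, and the cells of the messages $m_h$ for $h\in o$. The pin and tag data have entropy at most $\eps(\gamma)$. By the claim and (\ref{bp}), the cells are functions of these data and of $(W_\infty(h^*))_{h\in o}$. The number of cells does not depend on $r$, so martingale convergence gives $\limsup_rH(\mathrm{Out}\mid\mathrm{In})\le\eps(\gamma)$.

The vector $\mathrm{In}$ is a function of $\cO_{r+1}$ and the tags at its inner vertices. Hence $H(y_o\mid\mathrm{In})\ge H_V$.

Finally, the claim and martingale convergence give $\lim_rH(y_h\mid W(h),W(h^*))\le H_E$. The lemma follows from these four estimates.
\end{proof}

Combining Lemmas~\ref{bethe} and~\ref{factor} and letting $\gamma\to0$ gives (\ref{goal}). This completes the proof of Theorem~\ref{planted}.

\section{The lower bound and general degree sequences}\label{Lower}\label{General}

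We first finish the proof of Theorem~\ref{formula}. Let $\M$ be soft with $\delta(\M)\le\delta$. Let $(\hat G,x)$ be its planted pair and let $\sigma$ be the spins of the types. By (\ref{joint}), $H(x\mid\hat G)\ge n\Sigma(\M)-o(n)$. Bound the entropy of each $x_v$ by conditioning only on the spins in its universal cover up to a fixed large depth. This gives
\[
H(x\mid\hat G,\sigma)\le nH(x_o\mid\mbox{spin tree})+o(n).
\]
By the Gibbs variational principle,
\[
\ex\log Z(\hat G)\ge H(\sigma\mid\hat G)+n\,\ex\,\Phi(\nu(\hat G,\sigma))\ge n\val(\M)-o(n).
\]
Theorem~\ref{planted} and (\ref{transport}) now give, for uniform $G$,
\[
\liminf_{n\to\infty}\frac1n\ex\log Z(G)\ge\val(\M)-K\sqrt{\bd\,\delta}.
\]
Take the supremum over $\M$ and let $\delta\to0$. Together with Section~\ref{Upper}, this proves Theorem~\ref{formula}.

\medskip\noindent{\bf Proof of Theorem~\ref{main}.}
We return to the definition of $Z$ in terms of balls. When the degrees are bounded, the ball around a vertex agrees with the ball in the universal cover unless it contains a cycle. The expected number of short cycles is bounded, so Theorem~\ref{formula} holds for this $Z$ too. The bound (\ref{azuma}) also applies to it.

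Now let the degrees be arbitrary. By (\ref{sparse}) they are uniformly integrable. So a set of at most $\eps n$ vertices has total degree at most $\eps'n$, where $\eps'\to0$ as $\eps\to0$, uniformly in $n$. By iteration, the same holds for the size of its $\rho$-neighbourhood in any multigraph whose degrees are at most $\dd(n)$. Applying this to the vertices of large degree shows that the profiles of all such multigraphs lie in one compact set $\mathcal{K}$. A continuous function on $\mathcal{K}$ is a uniform limit of Lipschitz functions. So it suffices to prove (ii) for Lipschitz $\Phi$, and only continuity on $\mathcal{K}$ is needed.

Let $G$ be a uniform configuration. Delete points so that $d_v$ becomes $\min\{d_v,\Delta\}$, deleting one further point if parity requires it. Rematch uniformly the points that have lost their partners. By symmetry the result $G^\Delta$ is a uniform configuration with bounded degrees. By the previous paragraph, for large $n$ we always have
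\[
|\log Z(G)-\log Z(G^\Delta)|\le\eps_\Delta n,\qquad\mbox{where }\eps_\Delta\to0\mbox{ as }\Delta\to\infty.
\]
The limits $\varphi_\Delta$ that Theorem~\ref{formula} gives for $G^\Delta$ therefore form a Cauchy sequence. Its limit $\varphi$ depends only on $\la$ and $\Phi$. Applying (\ref{azuma}) to $G^\Delta$ with $\Delta$ large gives
\[
\p\big[|\log Z(G)-\varphi n|>\eps n\big]=e^{-\Omega(n)}.
\]
Bollob\'as and Riordan~\cite{BR2} proved that under (\ref{sparse}) the configuration $G$ is simple with probability $e^{-o(n)}$. Conditioned on being simple, it is distributed as $G_n$. This proves (ii).

For (i), fix $P\in\mathcal{K}$ and $\beta>0$, and take $\Phi(P')=-\beta\,d_{TV}(P',P)$. Then
\[
0\le\frac{\log Z(G_n)}{\beta n}+d_{TV}(P,Q(G_n))\le\frac{\log|S|}{\beta}.
\]
As $\beta$ is arbitrary, (ii) shows that $d_{TV}(P,Q(G_n))$ converges to a constant, with exponentially small error probabilities. These functions of $P$ are 1-Lipschitz on a compact set, so they converge uniformly.

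The Hausdorff distance between two compact subsets of $\mathcal{K}$ is the uniform distance between their distance functions. Moreover, the non-empty compact subsets of $\mathcal{K}$ form a compact space. Hence the limit is the distance function of a compact set $Q$, and $Q(G_n)\to Q$.
\hspace*{\fill}\rule{1ex}{1.4ex}

\medskip\noindent{\bf Proof of Corollary~\ref{attack}.}
Take $\rho=1$. By uniform integrability, the number of edges with given spins at their ends, divided by $n$, is a continuous function on $\mathcal{K}$. So (c) follows from Theorem~\ref{main}(ii).

Components with at most $\alpha n$ vertices can be grouped into $\lceil2/\alpha\rceil$ classes with at most $\alpha n$ vertices each, by merging classes for as long as possible. Use these classes as spins. Then $\tau^{bond}_\alpha(G_n)/n$ is the minimum of a continuous cost, the density of edges between different classes, over $Q(G_n)\cap\mathcal{C}$. Here $\mathcal{C}$ is the closed set of profiles in which every class has density at most $\alpha$.

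By Theorem~\ref{main}(i) and compactness, this minimum is asymptotically at least the minimum over $Q\cap\mathcal{C}$. Conversely, a minimiser in $Q\cap\mathcal{C}$ is approximated by an assignment on $G_n$ whose classes are too large by only $o(n)$ vertices. Isolating these vertices costs $o(n)$ further edges. So the two minima agree in the limit.

For $\tau^{site}_\alpha$, add a spin for the deleted vertices and let the cost be its density. In $\mathcal{C}$ we now also forbid edges between different undeleted classes. An approximate solution is repaired by deleting $o(n)$ more vertices. For (b), use two classes of density $1/2$, and repair an approximate solution by moving $o(n)$ vertices.
\hspace*{\fill}\rule{1ex}{1.4ex}

\end{document}
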